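# The pointed sphere conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Cornulier's pointed sphere conjecture: if a negatively curved homogeneous manifold is not quasi-isometric to a symmetric space, then all its self quasi-isometries fix a common boundary point. The new ingredient is that the only Carnot groups with a quasiconformal inversion are the Iwasawa groups of rank one.

## 1. Introduction

Every homogeneous Riemannian manifold of negative curvature is isometric to a *Heintze group* $S=N\rtimes_D\mathbb R$ with a left-invariant metric [He]. Here $N$ is simply connected and nilpotent, and the eigenvalues of the derivation $D$ have positive real parts. The boundary of $S$ is the sphere $N\cup\{\infty\}$. The group $S$ fixes $\infty$ and is transitive on $N$.

Shanmugalingam and Xie [SX] treated $N=\mathbb R^n$ with $D$ diagonal and not scalar. Their rigidity theorem starts from the fact, which they attribute to Kleiner, that every self quasi-isometry fixes $\infty$. The *pointed sphere conjecture* [Co, Conjecture 19.104] predicts that symmetric spaces are the only exceptions. We prove it.

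**Theorem A.** *If a Heintze group is not quasi-isometric to a rank one symmetric space, then each of its self quasi-isometries fixes the boundary point $\infty$.*

An *inversion* of a Carnot group $N$ is a quasiconformal homeomorphism $f$ of $N\setminus\{0\}$ with $f(x)\to\infty$ as $x\to0$ and $f(x)\to0$ as $x\to\infty$.

**Theorem B.** *A Carnot group has an inversion if and only if it is the Iwasawa group of a rank one symmetric space: $\mathbb R^n$, a Heisenberg group, a quaternionic Heisenberg group, or the octonionic Heisenberg group.*

Theorem B also confirms, for Carnot groups, the characterization of rank one boundaries by homogeneity and quasi-invertibility conjectured in [FL].

**Previous results.** After work of Pansu [Pa2], Kleiner, Shanmugalingam–Xie [SX] and Xie [Xi], Carrasco Piaggio [CP] proved the conjecture for all purely real Heintze groups that are not of Carnot type. In Carnot type it was known, or follows from known results, in these cases:

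- The graded automorphisms act conformally on the first layer [Pa1, CC, CO].
- They act reducibly on the first layer [LX], [LPX, Proposition 5.1].
- $N$ is nonrigid in the sense of Ottazzi–Warhurst [KMX1, KMX2].
- $N$ is a group of upper unitriangular matrices [KMX3].

For the remaining rigid groups, the obstacle is that quasiconformal maps are not known to be smooth, or even locally bilipschitz. These are the Regularity Conjecture and Xie's conjecture, both stated in [KMX1]. We neither assume nor prove them.

**Method.** Let $E$ be an extreme weight space of the automorphism group on the first layer. If $\dim E\ge2$, an inversion produces a compact cycle all of whose moments vanish (§3). If $\dim E=1$, it produces solutions with bounded support of certain linear equations, so these equations cannot be overdetermined (§4). A classification (§5) then leaves only abelian groups, Heisenberg groups and one five-dimensional group, which is excluded by positivity (§6).

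Our main analytic tool is the pullback theorem of Kleiner, Müller and Xie. The filtration of forms is Rumin's [Ru]. The fibre sums in §3 are inspired by the theory of holomorphic chains [Al], and the dichotomy in §4 by Tanaka's finite type criterion [Ta].

## 2. Preliminaries and first reductions

Let $N$ be a Carnot group with Lie algebra $\mathfrak n=V_1\oplus\dots\oplus V_s$, dimension $n$, homogeneous dimension $Q$ and dilations $\delta_t$. We use exponential coordinates and regard elements of $\mathfrak n$ as left-invariant vector fields. For $\xi\in V_1^*$, let $x_\xi$ be the corresponding coordinate function. The enveloping algebra $\mathcal U$ of $\mathfrak n_{\mathbb C}$ is the algebra of left-invariant differential operators. We write $P^t$ for the formal transpose of $P\in\mathcal U$.

Forms have complex coefficients. Let $\Lambda^k_w$ be the space of left-invariant $k$-forms with $\delta_t^*\alpha=t^w\alpha$. The *level* $\operatorname{lev}\omega$ of a form is the largest $w$ such that $\omega$ takes values in $\Lambda_{\ge w}$, with $\operatorname{lev}0=\infty$. The differential $d_0$ on left-invariant forms preserves $w$, so $H^k(\mathfrak n)=\bigoplus_wH^k_w$. Poincaré duality pairs $H^k_w$ with $H^{n-k}_{Q-w}$.

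We use the following known results.

**(S)** [Vo] A continuous $W^{1,p}_{\rm loc}$ map $\varphi$ from an open subset of $N$ to a Carnot group, with $p>Q$, has a Pansu differential $D\varphi$ almost everywhere. If the target is $N$, then $\varphi$ maps null sets to null sets and satisfies the area formula.

**(Q)** [Pa1, HK, KMX1] A quasiconformal homeomorphism $f$ between domains of $N$, $n\geq2$, is $W^{1,p}_{\rm loc}$ for some $p>Q$. Almost everywhere, $Df$ is a graded automorphism and $\|Df|_{V_1}\|^Q\le C|\det Df|$. The sign of $\det Df$ is constant, being the local degree.

**(P)** [KMX1, Pullback Theorem] For $\varphi$ as in (S), put $\varphi_P^*\omega=(D\varphi)^*(\omega\circ\varphi)$. Let $\omega$ be a smooth $k$-form on the target and $\eta$ a smooth compactly supported $(n-k-1)$-form on the domain. If $\operatorname{lev}\omega+\operatorname{lev}d\eta\ge Q$ and $\operatorname{lev}d\omega+\operatorname{lev}\eta\ge Q$, then
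$$\int\varphi_P^*d\omega\wedge\eta+(-1)^k\int\varphi_P^*\omega\wedge d\eta=0 .$$

**(L)** [CC], [CO, Theorem 4.1] Suppose $N$ is not a rank one Iwasawa group. A quasiconformal map on a domain of $N$ whose differential is almost everywhere a similarity of $V_1$ is the restriction of an affine map.

**Theorem B implies Theorem A.** We may replace $S$ by a purely real Heintze group without changing its quasi-isometry class or the point $\infty$ [Co]. By [CP] we may assume that $N$ is a Carnot group and that $\mathbb R$ acts by dilations. A quasi-isometry induces a homeomorphism of $N\cup\{\infty\}$ that is quasi-Möbius, hence quasiconformal, for the Carnot metric. If it moves $\infty$, composing it with two left translations gives an inversion. Then $N$ is an Iwasawa group, and $S$ is quasi-isometric to the corresponding symmetric space. ∎

Rank one Iwasawa groups have conformal inversions, so only the other direction of Theorem B needs proof. We begin with a uniqueness lemma.

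**Lemma 2.1.** *Let $0\ne P\in\mathcal U$. If $u\in L^1_{\rm loc}(N\setminus\{0\})$ has bounded support and $Pu=0$ on $N\setminus\{0\}$, then $u=0$.*

*Proof.* We induct on $n$. For $n=1$ this is uniqueness for ordinary differential equations.

Let $0\ne Z\in V_s$, and let $z$ be a linear coordinate with $Zz=1$. Write $P=Z^kP'$, where $P'$ induces a nonzero operator $\bar P$ on $\bar N=N/\exp\mathbb RZ$. The fibre integrals $u_j=\int z^ju\,dz$ lie in $L^1_{\rm loc}(\bar N\setminus\{0\})$ and have bounded support.

If $u\neq0$, there is a least $j$ with $u_j\ne0$. For $\psi\in C_c^\infty(\bar N\setminus\{0\})$ we have
$$P^t(z^{j+k}\psi)=cz^j\bar P^t\psi+\sum_{i<j}z^i\psi_i,$$
with $c\ne0$ and $\psi_i\in C_c^\infty(\bar N\setminus\{0\})$. Integrating against $u$ gives $\bar Pu_j=0$, contradicting the induction hypothesis. ∎

From now on, **suppose that $f$ is an inversion and that $N$ is not a rank one Iwasawa group.** In particular $n\ge3$. Let $G\subset GL(V_1)$ be the real algebraic group of graded automorphisms, and $\mathfrak g$ its Lie algebra.

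The group $G$ is irreducible on $V_1$. Otherwise there are nonzero $X\in V_1$ and $\xi\in V_1^*$ with $\xi(GX)=0$. Then $x_\xi\circ f$ is constant on almost every $X$-line. It tends to $0$ at infinity, so it vanishes identically, which is absurd.

Thus $G$ is reductive. By [Mo] there is an inner product on $V_1$ for which $G$ is closed under transposition. Let $\mathfrak a$ be a maximal abelian space of symmetric elements of $\mathfrak g$, with the trace inner product. It contains the identity $I$ of $V_1$. If $\mathfrak a=\mathbb RI$, then $G$ consists of similarities, contradicting (L).

So $\mathfrak a\neq\mathbb RI$. Let $\mu$ be a weight of $\mathfrak a$ on $V_1$ of maximal length, and let $E\subsetneq V_1$ be its weight space. Define $\ell\in\mathfrak a$ by
$$\lambda(\ell)=|\mu|^2\lambda(I)-\langle\lambda,\mu\rangle\qquad(\lambda\in\mathfrak a^*).$$
The eigenvalues of $\ell$ on $\mathfrak n$ are nonnegative, and its kernel $\mathfrak n_0$ is generated by $E$. Put $N_0=\exp\mathfrak n_0$. Projection along the other eigenspaces is a homomorphism $\pi:N\to N_0$.

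## 3. The case $\dim E\ge2$

Extend the inner product bilinearly, and fix $0\ne X\in E_{\mathbb C}$ with $(X,X)=0$. Let $\mathfrak g_\beta$ denote the root spaces of $\mathfrak a$, and put $\mathfrak u=\bigoplus_{\beta(\ell)>0}\mathfrak g_\beta$.

**Lemma 3.1.**

(a) *For $A\in G$, either $\pi A|_E=0$, or $\pi A|_E$ is invertible and $A(\pi A|_E)^{-1}=e^u|_E$ for some $u\in\mathfrak u$.*

(b) *If $\beta(\ell)>0$, $v\in\mathfrak g_\beta$ and $vE\subset\mathfrak g_\beta^{\mathbb C}X$, then $v=0$.*

*Proof.* Root spaces with $\beta(\ell)\le0$ annihilate $E$.

(a) Choose positive roots satisfying $\beta(\ell)\le0$. The Bruhat decomposition gives $A=u^-wu^+$, where $w$ normalizes $\mathfrak a$. Here $u^+$ fixes $E$ pointwise and, by transposition, $\pi u^-=\pi$ on $V_1$. If $wE\ne E$, then $wE$ is another weight space and $\pi A|_E=0$. Otherwise $AE=u^-E=e^uE$ for some $u\in\mathfrak u$, and $\pi e^u|_E$ is the identity.

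(b) For $v',v''\in\mathfrak g_\beta^{\mathbb C}$, the element $[v''^T,v']$ centralizes $\mathfrak a$. It therefore acts on $E_{\mathbb C}$ as a scalar plus a skew operator, and
$$(v'X,v''X)=([v''^T,v']X,X)=0 .$$
So $\mathfrak g_\beta^{\mathbb C}X$ contains no nonzero real vector, and $vE=0$. But for $Y\in E$ we have $|vY|^2=([v^T,v]Y,Y)=\beta(\ell)|v|^2|Y|^2$. ∎

**Step 1: fibre sums.** Let $q<Q$ be the homogeneous dimension of $N_0$. By (Q) and Fubini, for almost every coset $gN_0$ the map $\varphi(y)=f(gy)$ belongs to $W^{1,p}_{\rm loc}(N_0,N)$, and $D\varphi=Df|_{\mathfrak n_0}$ almost everywhere. Choose such a coset, avoiding $0$, on which $F=\pi\circ\varphi$ is not identically zero.

The map $\varphi$ is injective and tends to $0$ at infinity. Hence $F$ is bounded, nonconstant, and proper over $N_0\setminus\{0\}$. Put $J=\det DF$. By Lemma 3.1(a), $DF=0$ almost everywhere on $\{J=0\}$, so $\{J\ne0\}$ has positive measure. On this set write
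$$D\varphi(y)\,DF(y)^{-1}|_E=e^{u(y)}|_E,\qquad u(y)=\sum u_\beta(y)\in\mathfrak u .$$

By (S), almost every fibre of $F$ is finite and consists of such points, and the nonempty fibres lie over a set of positive measure. Define
$$\Phi[h](x)=\sum_{F(y)=x}\operatorname{sgn}J(y)\,h(y).$$
For a complex polynomial $h$ on $N$, write $h$ also for $h\circ\varphi$. Let $\dot h(y)$ be the derivative of $h$ at $\varphi(y)$ along the left-invariant field $e^{u(y)}X$. Then $\Phi[h]$ is locally integrable on $N_0\setminus\{0\}$ and has bounded support. We claim that
$$X\Phi[h]=\Phi[\dot h]\quad\text{on }N_0\setminus\{0\}.\tag{3.1}$$

Let $\psi\in C_c^\infty(N_0\setminus\{0\})$ and $\omega=h\cdot\pi^*(\psi\,\iota_X\mathrm{vol}_{N_0})$. Since $\iota_X\mathrm{vol}_{N_0}$ is closed, $\operatorname{lev}\omega\ge q-1$ and $\operatorname{lev}d\omega\ge q$. Apply (P) with a cutoff function $\eta$ equal to $1$ near the support of $\psi\circ F$. This gives $\int\varphi_P^*d\omega=0$. The integrand vanishes where $DF=0$, and elsewhere it equals $J\,\big((X\psi)(F)\,h+\psi(F)\,\dot h\big)$. The area formula now gives (3.1).

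**Step 2: triangular coordinates.** Choose complex linear coordinates $z_1,\dots,z_m$ on $\ker\pi$, extended by zero on $\mathfrak n_0$, each belonging to one layer and one weight of $\mathfrak a$. Call the value of that weight at $\ell$ the *height* of the coordinate. For each root $\beta$ of $\mathfrak u$, arrange that the first-layer coordinates of weight $\mu+\beta$ include a basis of the annihilator of $\mathfrak g_\beta^{\mathbb C}X$. Call these basis elements *special*.

Order the coordinates by height. Within one height, put the special ones first and order the rest by layer.

*Claim. On almost every fibre of $F$, the function $\dot z_j$ is determined by $z_1,\dots,z_{j-1}$.*

The set $\{J\ne0\}$ is a countable union of Borel sets on which $F$ is bilipschitz. Let $z$ be a first-layer coordinate. If $z\circ\varphi\circ F^{-1}$ agrees on a set for two of the resulting inverse branches, then the two differentials agree at the density points of that set. Hence, on almost every fibre,
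$$z(y)=z(y')\ \Longrightarrow\ z(e^{u(y)}Y)=z(e^{u(y')}Y)\quad\text{for all }Y\in E .$$
The component of $e^uY$ of weight $\mu+\beta$ is $u_\beta Y$ plus terms involving only those $u_\gamma$ with $\gamma(\ell)<\beta(\ell)$. By Lemma 3.1(b) and induction on height, the special coordinates of height at most $c$ therefore determine all $u_\beta$ with $\beta(\ell)\le c$.

Now let $z_j$ have height $c$. By homogeneity under $\ell$ and the dilations, $\dot z_j$ is a polynomial in $F$, in $z_1,\dots,z_{j-1}$, and in the $u_\beta$ with $\beta(\ell)\le c$. If $z_j$ is special, only the $u_\beta$ with $\beta(\ell)<c$ occur. In either case the claim follows.

**Step 3: all moments vanish.** Well-order the monomials $z^\gamma$ lexicographically, comparing the exponent of $z_m$ first. Suppose that $\Phi[z^{\gamma'}]=0$ for all $\gamma'<\gamma$. On almost every fibre, which is a finite set, $\dot z_j$ agrees with some polynomial in $z_1,\dots,z_{j-1}$. So on that fibre $\sum_j(\partial z^\gamma/\partial z_j)\,\dot z_j$ is a linear combination of monomials preceding $z^\gamma$. By (3.1), $X\Phi[z^\gamma]=0$, and Lemma 2.1 gives $\Phi[z^\gamma]=0$.

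Thus all $\Phi[z^\gamma]$ vanish. Since $\varphi$ is injective, the $z_j$ separate the points of each fibre. So almost every fibre is empty, a contradiction.

## 4. The case $\dim E=1$

Let $\mathcal K$ be the skew field of fractions of the Noetherian domain $\mathcal U$. For any left $\mathcal U$-module $\mathcal F$, the space $\mathcal F\otimes\Lambda\mathfrak n^*$ has the differential
$$d(u\otimes\alpha)=\sum_iX_iu\otimes\xi^i\wedge\alpha+u\otimes d_0\alpha,$$
where $X_i$ and $\xi^i$ are dual graded bases. For $\mathcal F=C^\infty(N)$ this is the de Rham complex. If $\omega$ is a closed $k$-form of level at least $w$, its level $w$ part is $d_0$-closed. It defines a *leading class* $[\omega]\in\mathcal F\otimes H^k_w$.

**Definition.** A nonzero subspace $M\subset H^k_w$, with $k\ge1$, is *overdetermined* if every closed form $\omega\in\mathcal K\otimes\Lambda^k_{\ge w}$ with $[\omega]\in\mathcal K\otimes M$ has $[\omega]=0$.

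Let $\mathbf G$ be the group of graded automorphisms of $\mathfrak n_{\mathbb C}$. The commutant of $G$ is a division algebra preserving the line $E$, so it is $\mathbb R$. Hence $\mathbf G$ is irreducible on $V_1\otimes\mathbb C$. Since $\ell$ has a simple eigenvalue there, Clifford's theorem shows:

$(*)$ *The complexified first layer is a sum $U_1\oplus\dots\oplus U_r$ of pairwise non-isomorphic irreducible modules for the identity component, and the group permutes them transitively.*

In particular, the lines in $V_1^*\otimes\mathbb C$ fixed by some Borel subgroup form a single $\mathbf G$-orbit. This orbit contains the line spanned by a **real** covector $\xi$, namely the coordinate along $E$.

**Proposition 4.1.** *No $\mathbf G$-submodule of any $H^k_w$ is overdetermined.*

*Proof.* Suppose $M$ is one. Then $k<n$. Let $\widetilde M$ be the sum of $\Lambda^k_{>w}$ and the space of cocycles in $\Lambda^k_w$ with class in $M$. Let $\mathcal C$ be the quotient of $\mathcal U\otimes\widetilde M^*$ by the left submodule generated by the components of $d$. Thus $\operatorname{Hom}_{\mathcal U}(\mathcal C,\mathcal F)$ is the space of closed forms in $\mathcal F\otimes\widetilde M$.

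Let $\mathcal M\subset\mathcal C$ be the submodule generated by $M^*$. Both modules are graded and $\mathbf G$-equivariant. By hypothesis every homomorphism $\mathcal C\to\mathcal K$ kills $\mathcal M$, so $\mathcal M$ is a torsion module. Hence some nonzero $P\in\mathcal U$ annihilates the generators $M^*$.

For any such $P$ and any smooth closed $\widetilde M$-valued form $\alpha$ on $N$, we claim that
$$P[f_P^*\alpha]=0\quad\text{on }N\setminus\{0\}.\tag{4.1}$$
Here the class is taken pointwise; $f_P^*\alpha$ is $\widetilde M$-valued because $Df\in\mathbf G$.

To see this, let $c\in M^*$. There is a differential operator $B$ with $Pc([\omega])=B(d\omega)$ for all smooth $\widetilde M$-valued $\omega$. Given $\psi\in C_c^\infty(N\setminus\{0\})$, integration by parts produces a form $\eta$, supported in the support of $\psi$, such that
$$\omega\wedge d\eta=(P^t\psi)\,c([\omega])\,\mathrm{vol}$$
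for all such $\omega$. Taking $\omega$ of level greater than $w$ shows that $\operatorname{lev}d\eta\ge Q-w$. So (P) gives $\int f_P^*\alpha\wedge d\eta=0$, which is (4.1).

Now consider the graded module $\overline{\mathcal M}=\mathcal M/[\mathfrak n,\mathfrak n]\mathcal M$ over the polynomial ring on $V_1^*\otimes\mathbb C$.

*Suppose $\overline{\mathcal M}$ is finite-dimensional.* Then so is $\mathcal M$, by the following induction on $n$. If $s\geq 2$, take $0\ne Z\in V_s$. By induction $\mathcal M/Z\mathcal M$ is finite-dimensional, so $\mathcal M$ is finitely generated over $\mathbb C[Z]$. On $\mathcal M/(Z-1)\mathcal M$ the identity is a sum of commutators, so it has trace zero. This quotient therefore vanishes, and $\mathcal M$ has rank zero over $\mathbb C[Z]$.

We may consequently take $P=Y^j$, with $0\ne Y\in V_1$ and $j$ large. Apply (4.1) to a left-invariant form with class $0\ne a\in M$. It shows that $(Df)^*a$ is polynomial on almost every $Y$-line. This function is also in $L^{Q/w}$ outside the unit ball, by (Q) and because $f$ is bounded there. So it vanishes, contradicting the invertibility of $Df$.

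*Suppose $\overline{\mathcal M}$ is infinite-dimensional.* Its support is a nonzero closed $\mathbf G$-invariant cone. By Borel's fixed point theorem it contains $\xi$. So there is $0\ne a\in M$ such that $c\mapsto c(a)e^{x_\xi}$ defines a homomorphism $\mathcal M\to C^\infty(N)$. By homogeneity, so does $c\mapsto c(a)x_\xi^j$ for each $j$.

The polynomials on $N$ form the graded dual of $\mathcal U$. Homomorphisms into them correspond to graded linear functionals, so they extend from $\mathcal M$ to $\mathcal C$. Thus $x_\xi^ja$ is the leading class of a closed polynomial form. By (4.1) and Weierstrass approximation on compact sets,
$$P\big(\chi(x_\xi\circ f)\,(Df)^*a\big)=0\qquad\text{for all }\chi\in C(\mathbb R).$$
Take $0\ne\chi\in C_c(0,\infty)$. Then the function in parentheses is nonzero and has bounded support, contradicting Lemma 2.1. ∎

## 5. The algebraic classification

In this section everything is over $\mathbb C$. The *Cartan algebra* is the free nilpotent Lie algebra of rank $2$ and step $3$.

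**Theorem C.** *Let $\mathfrak n$ be a complex stratified Lie algebra. Let $G\subset GL(V_1)$ be a reductive algebraic group of graded automorphisms that contains the dilations and satisfies $(*)$. If no $G$-submodule of any $H^k_w$ is overdetermined, then $\mathfrak n$ is abelian, Heisenberg, or the Cartan algebra.*

We use two elementary facts.

- *Exactness.* The complex $\mathcal K\otimes\Lambda\mathfrak n^*$ is exact. Indeed, the cohomology of $\mathcal U\otimes\Lambda\mathfrak n^*$ is one-dimensional, and localization is exact and kills it.
- *Symbol principle.* Suppose $\sum_jY_{ij}a_j=0$ for all $i$, with $Y_{ij}\in\mathfrak n$ and $a_j\in\mathcal K$. If the matrix $(\zeta(Y_{ij}))$ is injective for some $\zeta\in\mathfrak n^*$, then $a=0$. To see this, clear denominators on the right and take top-degree terms in the Poincaré–Birkhoff–Witt filtration.

### 5.1 Faces

In this subsection $G$ may be any reductive group acting by graded automorphisms and containing the dilations. Let $T$ be a maximal torus and $W$ the Weyl group of $G^0$.

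Let $\phi$ be a face of the convex hull of the weights of $V_1$. Choose a cocharacter $\ell$ that is nonnegative on this polytope and vanishes on it exactly along $\phi$. By averaging, make $\ell$ invariant under the stabilizer of $\phi$ in $N_G(T)$. Let $G_\phi$ be the centralizer of $\ell$, and let $\mathfrak n_\phi$ be its fixed subalgebra. This subalgebra is generated by $V_\phi=V_1\cap\mathfrak n_\phi$.

The eigenvalues of $\ell$ on $H^*(\mathfrak n)$ are nonpositive. The zero eigenspace is $H^*(\mathfrak n_\phi)$, and restriction to $\mathfrak n_\phi$ is the projection onto it. Let $M_0\subset H^*(\mathfrak n_\phi)$ be a $G_\phi^0$-submodule, and let $\langle M_0\rangle$ be the $G^0$-module it generates. By highest weight theory, $\langle M_0\rangle$ restricts to $M_0$, and its weights lie in the convex hull of the $W$-translates of the weights of $M_0$.

Call $M_0$ *interior* if the negatives of its weights lie in the relative interior of the cone over $\phi$. In that case
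$$\langle M_0\rangle\text{ restricts to zero on }\mathfrak n_{\phi'}\quad\text{whenever }\dim\phi'=\dim\phi\text{ and }\phi'\notin W\phi.\tag{5.1}$$
Indeed, otherwise the cone over $\phi'$ would contain a relative interior point of the cone over some $W$-translate of $\phi$.

**Lemma 5.1.** *Let $M_0$ be an overdetermined $G_\phi$-submodule for $\mathfrak n_\phi$. If $M_0$ is interior, or if $G=G^0G_\phi$, then the $G$-module $M$ generated by $M_0$ is overdetermined for $\mathfrak n$.*

*Proof.* Under either hypothesis $M$ restricts to $M_0$; for the first, use (5.1) and $G=G^0N_G(T)$. Every nonzero submodule of $M$ is also a quotient of $M$, so it has nonzero restriction.

Suppose a closed form has a nonzero leading class in $\mathcal K\otimes M$. After applying an element of $G$, we may assume that this class restricts nontrivially to $\mathfrak n_\phi$. Restrict the form to $\mathfrak n_\phi$. Since $\mathcal K$ is a left vector space over the skew field of $\mathfrak n_\phi$, applying a suitable linear functional to the coefficients contradicts the hypothesis on $M_0$. ∎

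**Lemma 5.2.** *Let $\mathfrak e=\mathfrak e_1\oplus\mathfrak e_2\oplus\cdots$ be the subalgebra of a proper face, and let $\mathcal X=G\mathfrak e$ be its orbit in the Grassmannian. Assume one of the following:*

(a) *$\dim\mathfrak e_1=2$, $\mathfrak e_2\ne0$ and $\dim\mathcal X\le2$;*

(b) *$G$ is connected, and some $\zeta\in V_1^*$ is nonzero on every $g\mathfrak e_1$.*

*Then the $G$-module $M$ generated by the class of $\Lambda^{\rm top}(\mathfrak n/\mathfrak e)^*$ is overdetermined.*

*Proof.* The components of $\mathcal X$ are flag varieties. The unipotent radical of the stabilizer acts trivially on $\mathfrak e$. So $\mathfrak e$ and its layers define completely reducible homogeneous bundles on $\mathcal X$, which we denote by the same letters.

Put $b=\dim\mathfrak e$ and $L=\Lambda^b\mathfrak e^*$. Then $H^b(\mathfrak e)=L$ and $H^{b-1}(\mathfrak e)=L\otimes\mathfrak e_1$. Restriction gives maps to spaces of sections,
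$$H^b(\mathfrak n)\to\Gamma(L),\qquad H^{b-1}(\mathfrak n)\to\Gamma(L\otimes\mathfrak e_1).$$
Both are onto. On one component this follows from the Borel–Weil theorem, because they are onto on a fibre. In case (a), $H^b(\mathfrak e)$ and $H^{b-1}(\mathfrak e)$ are interior, so (5.1) lets us treat the components independently.

Let $a\in\mathcal K\otimes M$ be the leading class of a closed form. The generator of $M$ is Poincaré dual to $\mathfrak e$. So cup product makes $a$ a $\mathcal K$-valued functional on $\Gamma(L)$. Closedness at the next level gives
$$\sum_{X_i\in V_1}X_i\,a(\xi^i\wedge\beta)=0\qquad(\beta\in H^{b-1}(\mathfrak n)).$$
In other words, every section $\sigma=\sum\sigma^iX_i$ of $L\otimes\mathfrak e_1$ satisfies
$$\sum X_i\,a(\sigma^i)=0.\tag{5.2}$$

Equation (5.2) also holds for sections of $L\otimes\mathfrak e_2$. By complete reducibility, such a section is $\sum\sigma^{ij}[X_i,X_j]$ for an antisymmetric section $(\sigma^{ij})$ of $L\otimes\mathfrak e_1\otimes\mathfrak e_1$. Then $\sum_iX_i\sum_jX_j\,a(\sigma^{ij})=0$ by (5.2).

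Let $\mathfrak b=\mathfrak e_1\oplus\mathfrak e_2$ in case (a), and $\mathfrak b=\mathfrak e_1$ in case (b). Some $\zeta\in\mathfrak n^*$ is nonzero on every fibre of $\mathfrak b$; in case (a) this holds because $\dim\mathcal X<3=\operatorname{rank}\mathfrak b$. Contraction with $\zeta$ gives an exact Koszul complex
$$\cdots\to L\otimes\Lambda^2\mathfrak b\to L\otimes\mathfrak b\to L\to0 .$$
Its terms are direct summands of the bundles $\Lambda^j\mathfrak e^*$. They are thus completely reducible and globally generated, so they have no higher cohomology by Bott's theorem. Hence $\zeta:\Gamma(L\otimes\mathfrak b)\to\Gamma(L)$ is onto. The symbol principle applied to (5.2) gives $a=0$. ∎

When Lemma 5.2 is applied inside $\mathfrak n_\phi$, the resulting module is interior provided that the sum of the weights of $\mathfrak n_\phi/\mathfrak e$ lies in the relative interior of the cone over $\phi$. It suffices that some partial sum does.

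### 5.2 Two consequences of the hypothesis

Assume from now on the hypotheses of Theorem C.

**Lemma 5.3.** *Suppose the stabilizer of $\phi$ in $N_G(T)$ is transitive on the vertices of $\phi$.*

(a) *For $0<k<\dim\mathfrak n_\phi$, there is no one-dimensional $G_\phi$-submodule of $H^k(\mathfrak n_\phi)$.*

(b) *Let $K$ be a maximal compact subgroup of $[G_\phi,G_\phi]$. Some element of $K$ has a fixed space in $\mathfrak n_\phi$ of dimension at most one.*

*Proof.* (a) Let $\mathbb C\alpha$ be such a submodule. By duality there is another, $\mathbb C\beta$, with $\alpha\wedge\beta=\mathrm{vol}$. Their weights are invariant, hence proportional to the barycentre of $\phi$, so both are interior. By Lemma 5.1 neither is overdetermined for $\mathfrak n_\phi$. So there are closed forms on $\mathfrak n_\phi$ with leading classes $u\otimes\alpha$ and $v\otimes\beta$, where $u,v\ne0$.

Pair forms of complementary degree by $(u\otimes\alpha,v\otimes\beta)\mapsto u^tv\otimes\alpha\wedge\beta$. The differential is self-adjoint up to sign, so by exactness closed forms pair to zero. But our two forms pair to $u^tv\otimes\mathrm{vol}\ne0$.

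(b) The $K$-invariant cohomology is a sum of one-dimensional $G_\phi$-modules. By (a) it lies in degree zero and the top degree. Its graded Euler characteristic
$$\int_K\det(1-\delta_tg\mid\mathfrak n_\phi)\,dg$$
is therefore $1$ or $1\pm t^{j}$ with $j>0$. If every $g\in K$ fixed a plane, this polynomial would have a double zero at $t=1$. ∎

**Lemma 5.4.** *Let $R$ be a $G$-submodule of the kernel of the bracket $\Lambda^2V_1\to V_2$. Suppose there is $0\neq\zeta\in V_1^*$ such that $\zeta\wedge\eta$ annihilates $R$ only when $\eta\in\mathbb C\zeta$. Then $\mathfrak n$ is the Lie algebra generated by $V_1$ with defining relations $R$.*

*Proof.* The space $H^2(\mathfrak n)$ is dual to the space of minimal relations. So if the conclusion fails, the annihilator $M$ of $R$ in some $H^2_w$ is nonzero. We show that $M$ is overdetermined.

Let $\omega=d\lambda$ have coefficients in $\mathcal K$, level at least $w$, and leading class in $\mathcal K\otimes M$. Choose $Y\in V_1$ with $\zeta(Y)\ne0$. Subtracting $d(Y^{-1}\lambda(Y))$, we may assume that $\lambda(Y)=0$. Since $\omega$ annihilates $R$, we have $\sum c^{ij}X_i\lambda(X_j)=0$ for every antisymmetric tensor $(c^{ij})\in R$. The symbol principle gives $\lambda|_{V_1}=0$.

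On one-forms vanishing on $V_1$, the operator $d_0$ is injective. Hence $\lambda$ has level at least $w$, and the level $w$ part of $\omega$ is $d_0$-exact. ∎

Fix a Borel subgroup containing $T$, and let $\Delta$ be the subgroup of $G$ normalizing both. Then $G=G^0\Delta$. For a set $J$ of simple roots, let $G_J$ be the corresponding connected semisimple subgroup. Let $\varpi_\beta^\vee$ be the fundamental coweights and $\rho^\vee$ their sum. Let $v_i\in U_i$ be highest weight vectors, with weights $\mu_i$.

### 5.3 Proof of Theorem C when $r\ge2$

The group $\Delta$ permutes the $\mu_i$ transitively, so $\mu_i(\rho^\vee)$ is independent of $i$. Hence the $\mu_i$ are the vertices of a face $\phi_0$, with $V_{\phi_0}=\bigoplus\mathbb Cv_i$ and $G=G^0G_{\phi_0}$.

**Suppose $[v_i,v_j]=0$ for every edge of $\phi_0$.** Let $R$ be the $G$-module generated by these $v_i\wedge v_j$. View the components $\zeta_i\in U_i^*$ of a covector as sections of globally generated line bundles on the flag variety of $G^0$. For generic $\zeta$, no two of the divisors of the $\zeta_i$ share a component.

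If $\zeta\wedge\eta$ annihilates $R$, then $\eta_i/\zeta_i=\eta_j/\zeta_j$ along every edge. The edge graph is connected, so these ratios define a single rational function. It has no poles, so it is constant, and Lemma 5.4 applies.

It follows that $\mathfrak n$ surjects onto the free Lie algebra on each $U_i$, so $\dim U_i=1$. It also surjects onto the free Lie algebra on any pair $v_i,v_j$ not forming an edge. So every pair is an edge, and $\mathfrak n$ is abelian.

**Suppose instead that $[v_1,v_2]\ne0$ for an edge,** and let $\mathfrak e$ be the subalgebra of that edge. If $r\ge3$, Lemma 5.2(a) applies inside $\mathfrak n_{\phi_0}$, with $\mathcal X$ finite, and Lemma 5.1 gives a contradiction. So $r=2$. Choose $\tau\in\Delta$ exchanging $\mu_1$ and $\mu_2$.

If $G^0$ is a torus, then $G$ is the monomial subgroup of $GL_2$, and $[G,G]=\{\operatorname{diag}(c,c^{-1})\}$. Suppose $V_3\ne0$. By symmetry there are then no relations of degree at most $3$. The element $[v_1,[v_2,[v_1,v_2]]]$ spans bidegree $(2,2)$ of the free Lie algebra. If it vanishes in $\mathfrak n$, it is a minimal relation, contradicting Lemma 5.3(a). Otherwise $[G,G]$ fixes both it and $[v_1,v_2]$, contradicting Lemma 5.3(b). So $V_3=0$, and $\mathfrak n$ is Heisenberg.

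If $G^0$ is not a torus, choose a simple root $\alpha$ with $\langle\mu_1,\alpha^\vee\rangle>0$, and put $J=\{\alpha,\tau\alpha\}$. The weight $\mu_1-\mu_2$ vanishes on $\rho^\vee$ and on $\varpi^\vee_\alpha+\varpi^\vee_{\tau\alpha}$, hence on $\sum_{\beta\notin J}\varpi_\beta^\vee$. Maximizing this last coweight defines a face $\phi$ for which $V_\phi$ is the $G_J$-module generated by $v_1$ and $v_2$.

The vector $[v_1,v_2]$ generates an irreducible $G_J$-module $Y\subset\mathfrak n_\phi$. Its highest weight $\nu=\mu_1+\mu_2$ is positive on the coroots of $J$. There are three possible types for $J$.

- **Type $A_1$.** The weight $\nu-\alpha$ of $Y$ is interior, since $\langle\nu,\alpha^\vee\rangle\ge2$. Lemma 5.2(a) applies to $\mathfrak e\subset\mathfrak n_\phi$, and Lemma 5.1 gives a contradiction.

- **Type $A_1\times A_1$.** The sum $s_\alpha\nu+s_{\tau\alpha}\nu$ of two weights of $\mathfrak n_\phi/\mathfrak e$ is interior. The same two lemmas give a contradiction.

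- **Type $A_2$.** Here $\tau$ exchanges the two roots, so it preserves $\phi$, and Lemma 5.3 applies. The module $Y$ has highest weight $(p,p)$ with $p\ge1$, so its zero weight space has dimension $p+1\ge2$. On $\mathfrak n_\phi$ the group $G_\phi$ acts as $G_JC$, where $C$ preserves a pinning of $G_J$. The group $C$ permutes the lines $\mathbb Cv_1$ and $\mathbb Cv_2$, so it acts on $[v_1,v_2]$ by a character. Thus $[C,C]$ fixes this vector and centralizes $G_J$. Hence $[G_\phi,G_\phi]$ acts on $Y$ through $G_J$, contradicting Lemma 5.3(b).

### 5.4 Proof of Theorem C when $r=1$

Write $v=v_1$ and $\mu=\mu_1$. Let $\Sigma$ be the set of simple roots with $\langle\mu,\alpha^\vee\rangle>0$. Since $G$ acts faithfully, $\Sigma$ meets every simple factor. If $\Sigma=\emptyset$, then $\mathfrak n=\mathbb C$. Otherwise let $e_{-\alpha}$ denote negative simple root vectors.

**Case 1: $[v,e_{-\alpha}v]=0$ for some $\alpha\in\Sigma$.** Let $R$ be the $G$-module generated by $v\wedge e_{-\alpha}v$. View covectors as sections of a line bundle on the flag variety. If $\zeta\wedge\eta$ annihilates $R$, then $\eta/\zeta$ is constant along the fibres of the $\mathbb P^1$-fibration associated with $\alpha$. Its polar divisor is therefore a union of fibres on which $\zeta$ vanishes.

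Vanishing on a fibre imposes at least two linear conditions on $\zeta$. So for generic $\zeta$ these fibres fill a set of codimension at least two. Then $\eta/\zeta$ is constant, and Lemma 5.4 applies.

Consider the finite-dimensional Lie algebra generated by $v$ and the $e_{-\beta}$ inside $\operatorname{Lie}(G)\ltimes\mathfrak n$. It is thus presented by the Serre relations among the $e_{-\beta}$, together with
$$(\operatorname{ad}e_{-\beta})^{\langle\mu,\beta^\vee\rangle+1}v=0\quad\text{for all }\beta,\qquad(\operatorname{ad}v)^2e_{-\beta}=0\quad\text{for }\beta\in\Delta\alpha .$$
If some $\beta\in\Sigma$ were outside $\Delta\alpha$, killing all generators except $v$ and $e_{-\beta}$ would give an infinite-dimensional quotient. So $\Sigma=\Delta\alpha$.

These are now the Serre relations of a connected generalized Cartan matrix, with one extra node for $v$. The positive part of the corresponding Kac–Moody algebra is finite-dimensional, so the matrix has finite type [Ka]. By Serre's theorem, $\mathfrak n$ is the nilradical of the maximal parabolic subalgebra attached to the extra node.

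This node is no shorter than its neighbours, and diagram automorphisms fixing it permute its neighbours transitively. So it is an end node, the middle node of $A_{2l-1}$, or the centre of $D_4$. The Dynkin tables leave three possibilities:

1. The node has coefficient $1$ in the highest root. Then $\mathfrak n$ is abelian.
2. It is the only simple root not orthogonal to the highest root. Then $\mathfrak n$ is Heisenberg.
3. In Bourbaki's numbering, it is $(F_4,\alpha_4)$, $(E_7,\alpha_2)$, $(E_8,\alpha_2)$ or $(E_8,\alpha_1)$.

In the last four cases no nontrivial diagram automorphism of $G^0$ fixes $\mu$, so $G$ is connected by Schur's lemma. Choose a face $\phi$ as follows.

| Node | $J$ | $G_J$-module $V_\phi$ |
|---|---|---|
| $(F_4,\alpha_4)$ | $\{1,2,3\}$ | spin module $\mathbb C^8$ of $B_3$ |
| $(E_7,\alpha_2)$, $(E_8,\alpha_2)$ | $\{3,4,5\}$ | $\Lambda^2\mathbb C^4$ of $A_3$ |
| $(E_8,\alpha_1)$ | $\{2,3,4,5\}$ | $\mathbb C^8$ of $D_4$ |

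Each $V_\phi$ has a $G_J$-invariant nondegenerate quadratic form, and some cocharacter of $G_J$ has just two, opposite, eigenvalues on it. This gives a subface with $\mathfrak e_1$ maximal isotropic. A non-isotropic covector annihilates no maximal isotropic subspace. So Lemmas 5.2(b) and 5.1 exclude these four cases.

**Case 2: $[v,e_{-\alpha}v]\ne0$ for every $\alpha\in\Sigma$.** For a set $J$ of one or two simple roots, consider the face with $V_\phi$ the $G_J$-module generated by $v$. The outer automorphism group of $\operatorname{Lie}(G_J)$ has order at most two. By Schur's lemma, $[G_\phi,G_\phi]$ therefore acts through $G_J$. Lemma 5.3 gives:

$(\dagger)$ *The zero weight of $G_J$ has multiplicity at most one in $\mathfrak n_\phi$. If $\dim V_\phi>2$, no nonzero $G_J$-invariant bivector is a relation.*

For each $\alpha\in J\cap\Sigma$, the second layer of $\mathfrak n_\phi$ contains the module of highest weight $2\mu-\alpha$.

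Take $J=\{\alpha\}$ with $\alpha\in\Sigma$, so that $V_\phi=S^k\mathbb C^2$ and the second layer contains $S^{2k-2}\mathbb C^2$. If $k$ is even, both layers have a zero weight. If $k\ge3$ is odd, the bracket of the invariant bivector supplies a second zero weight. So $k=1$ by $(\dagger)$.

If $G^0$ has semisimple rank one, then $V_1=\mathbb C^2$. Every nonzero even layer has a zero weight, so $V_4=0$. Also $V_3$ is a quotient of the irreducible module $\mathbb C^2$. Thus $\mathfrak n$ is Heisenberg or the Cartan algebra.

Suppose the semisimple rank is at least two. If $\Sigma$ contains two roots $\alpha,\beta$, take $J=\{\alpha,\beta\}$. On $G_J$ the weight $\mu$ is half the sum of the positive roots. So $2\mu-\alpha$ and $2\mu-\beta$ lie in the root lattice, and both modules have a zero weight. This contradicts $(\dagger)$.

Hence $\Sigma=\{\alpha\}$. Take $J=\{\alpha,\beta\}$ with $\beta$ adjacent to $\alpha$. Then $V_\phi$ is a fundamental module of $G_2$, $B_2$ or $A_2$.

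- For $G_2$, and for the module $\mathbb C^5$ of $B_2$, the first two layers both have a zero weight. This contradicts $(\dagger)$.
- For the module $\mathbb C^4$ of $B_2$, the second layer contains $\mathbb C^5$ and, by $(\dagger)$, an invariant line. This again gives two zero weights.
- For $A_2$, let $\lambda_1,\lambda_2,\lambda_3$ be the weights of $V_\phi$. The edge $[\lambda_1,\lambda_2]$ satisfies Lemma 5.2(a) with $\mathcal X=\mathbb P^2$. The sum $(\lambda_1+\lambda_3)+(\lambda_2+\lambda_3)$ is interior, so Lemma 5.1 gives a contradiction.

This proves Theorem C. ∎

## 6. The Cartan group and the end of the proof

Return to the real group $N$ with its inversion $f$. By §3, $\dim E=1$. By Proposition 4.1 and Theorem C, $\mathfrak n_{\mathbb C}$ is abelian, Heisenberg or the Cartan algebra, and hence so is $\mathfrak n$. The first two are Iwasawa algebras. It remains to exclude the Cartan algebra.

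Here $Q=10$, and the layers have dimensions $2,1,2$. Let $Z$ span $V_2$, with dual form $\tau$. For $\zeta\in V_1^*$ define $\theta_\zeta\in V_3^*$ by $\theta_\zeta([Y,Z])=\zeta(Y)$, so that $d\theta_\zeta=-\zeta\wedge\tau$. Take nonzero real covectors $\xi,\zeta$ and nonnegative functions $\chi,\psi\in C_c^\infty(0,\infty)$. The forms
$$\alpha=\chi(x_\xi)\,\xi\wedge\theta_\xi,\qquad\beta=\psi(x_\zeta)\,\zeta\wedge\tau\wedge\theta_\zeta$$
are closed, of levels $4$ and $6$. Put $A=Df|_{V_1}$. Then
$$f_P^*\alpha\wedge\beta=c\,\chi(x_\xi\circ f)\,\psi(x_\zeta)\,\det A\cdot\det(A^*\xi,\zeta)^2\,\mathrm{vol}\tag{6.1}$$
for a constant $c\ne0$. Since $\det Df=(\det A)^5$, this expression has constant sign by (Q).

The form $f_P^*\alpha$ is supported in a closed ball $B$ centred at $0$. Choose a primitive of $\beta$ that vanishes near $0$, and multiply it by a cutoff equal to $1$ near $B$. Call the result $\eta$.

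Since $\mathfrak n$ is free nilpotent of step $3$, $H^2(\mathfrak n)$ is concentrated in level $4$. By duality, $H^3(\mathfrak n)$ is concentrated in level $6$. So if $d\eta$ has level $w<6$, its lowest component is $d_0$-exact. We remove that component by subtracting from $\eta$ a form of level $w$ with compact support disjoint from $B$. After finitely many steps, $\operatorname{lev}d\eta\ge6$ and $d\eta=\beta$ on $B$.

Now (P) gives $\int f_P^*\alpha\wedge\beta=0$. By (6.1), $A^*\xi$ is proportional to $\zeta$ almost everywhere on $\{x_\xi\circ f>0,\ x_\zeta>0\}$. Choose two independent covectors $\zeta$ for which $x_\zeta$ is positive at a common point of the open set $\{x_\xi\circ f>0\}$. Then $A^*\xi=0$ on a set of positive measure, contradicting (Q).

This proves Theorem B, and with it Theorem A. ∎
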